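\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\deff}{\stackrel{\rm def}{=}}
\DeclareMathOperator{\wt}{wt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{The Number of Perfect Codes, Tilings by $(0.5,n)$-Crosses, and Bent Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The enumeration of binary perfect codes, or equivalently of integer tilings by $(0.5,n)$-crosses, is a long-standing problem. The known upper bound on the double logarithm of their number, from 1995, is $n-O(\log n)$. In this paper it is reduced to $n-\sqrt{\pi n/2}+O(\log n)$, and a similar bound is proved over every alphabet. The difference of two perfect codes is a short vector in a certain lattice. We compute the volume of this lattice and apply the reverse Minkowski theorem. The same method shows that there are at most $2^{2^{n-\sqrt{n/(2\pi)}+O(\log n)}}$ bent functions in $n$ variables, whereas the earlier bounds have the form $2^{\Theta(2^n)}$. This disproves Tokareva's conjecture on sums of two bent functions.
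\end{abstract}

\noindent {\bf Keywords:} bent function, cross, enumeration, lattice, perfect code, tiling.

\medskip

\noindent {\bf AMS subject classifications:} 05A16, 11H31, 52C22, 94B25, 94D10.

\section{Introduction}
\label{sec:intro}

Two basic questions about a shape are whether it tiles the space and in how many ways it does so. For crosses both questions are tied to coding theory~\cite{GoWe,StSz}. The $(0.5,n)$-\emph{cross} is obtained from an $n$-dimensional unit cube by attaching half of a unit cube to each facet. Buzaglo and Etzion~\cite{BuEt} answered the first question for translation vectors in $\frac12\Z^n$: such a tiling exists exactly when $n=2^t-1$ or $n=3^t-1$. They also showed that the tilings with integer translation vectors are in one-to-one correspondence with the binary perfect single-error-correcting codes of length $n$. The second question is therefore the enumeration problem for perfect codes, which is one of the central open problems on these codes~\cite{EtVa94,EtVa98}.

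Let $N_q(n)$ be the number of perfect single-error-correcting codes of length $n$ over $q$ symbols. All logarithms are to base 2 unless another base is shown. For $n=2^t-1$ it is known that
\begin{equation}
\label{eq:old}
\frac{n+1}{2}-\log(n+1)\;\leq\;\log\log N_2(n)\;\leq\; n-\frac32\log n+O(\log\log n).
\end{equation}
The lower bound comes from the construction of Vasil'ev~\cite{Vas} from 1962. Later constructions, such as those of Phelps~\cite{Phe} and of Krotov and Avgustinovich~\cite{KrAv}, improve it by terms which tend to zero. The upper bound was proved by Avgustinovich~\cite{Avg} in 1995, by showing that a perfect code is determined by its codewords in a middle layer of the cube. A set of words on which any two perfect codes differ is called a \emph{testing set}, so the middle layer is a testing set of size $\Theta(2^n/\sqrt n)$. Linear algebra over $\R$ cannot produce a smaller one, since this size is the dimension of the solution space of the equations which define a perfect code. To our knowledge the upper bound in~(\ref{eq:old}) has not been improved.

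In this paper we prove that
\begin{equation}
\label{eq:new}
\log\log N_2(n)\;\leq\; n-\sqrt{\pi n/2}+\log n+O(1).
\end{equation}
Thus the bound on $\log N_2(n)$ is reduced by a factor which is larger than every power of $n$. More generally, for every fixed $q\geq2$ we prove that
$$
\log N_q(n)=O\big(n\,q^{\,n-\sqrt{\pi n/q}}\big),
$$
and that there is a testing set of size $O(n^2q^{\,n-\sqrt{\pi n/q}})$. Bounds of the same form are obtained for all the $\frac12\Z$-tilings with a $(0.5,n)$-cross, where $n$ is odd, and for equitable partitions. We do not close the gap in~(\ref{eq:old}), and the coefficient of $n$ remains unknown.

The proof uses the integrality of the solutions. The integer solutions of the homogeneous equations form a lattice, which contains the difference of any two perfect codes. We compute the volume of this lattice exactly and find that it is $2^{\Theta(\sqrt n)}$ per dimension. By symmetry, no sublattice has a smaller volume per dimension. The reverse Minkowski theorem of Regev and Stephens-Davidowitz~\cite{ReSt} states that such a lattice has few short vectors. This theorem is the only deep result that we use. The symmetry argument is standard in the theory of semistable lattices~\cite{Bos,Gra}, and the computation of the volume uses a basis from the theory of inclusion matrices~\cite{Bie,Fra,Wil}.

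The method applies to another well known enumeration problem. Let $B(n)$ be the number of bent functions in $n$ variables, where $n$ is even. For $n\geq 4$ a bent function has degree at most $n/2$~\cite{Rot}, and hence $\log B(n)\leq(\frac12+o(1))2^n$. The best bound known to us is $\log B(n)\leq(\frac{11}{32}+o(1))2^n$, due to Potapov~\cite{Pot}. Tokareva~\cite{Tok} conjectured that every Boolean function of degree at most $n/2$ is a sum of two bent functions, which would imply that $\log B(n)\geq\frac14 2^n$. We prove that
$$
\log B(n)=O\big(n^2\,2^{\,n-\sqrt{n/(2\pi)}}\big)=o(2^n),
$$
so the conjecture is false for all large even $n$.

The paper is arranged as follows. Section~\ref{sec:basic} contains the definitions and the facts on lattices which are needed. In Section~\ref{sec:lattice} we study the lattice of integer eigenfunctions of the Hamming graph and compute its volume. In Section~\ref{sec:codes} we derive the bounds for perfect codes and tilings, and show that the order $\sqrt n$ of the saving is the limit of the method. Bent functions are treated in Section~\ref{sec:bent}.

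\section{Basic Concepts}
\label{sec:basic}

Let $Q\deff\{0,1,\ldots,q-1\}$, where $q\geq2$ is any integer. The Hamming distance between $X,Y\in Q^n$ is denoted by $d_H(X,Y)$, and $\wt(X)$ is the number of nonzero entries of $X$. A set $\cC\subseteq Q^n$ is a \emph{perfect code} if every word of $Q^n$ is at distance at most one from exactly one word of $\cC$. In this case $|\cC|=q^n/(n(q-1)+1)$. The characteristic function of a set $\cC$ is denoted by $1_\cC$.

The real functions on a finite set form a Euclidean space, in which $\|f\|^2\deff\sum_X f(X)^2$. The \emph{adjacency operator} acts on the functions on $Q^n$ by
$$
(Af)(X)\deff\sum_{Y\,:\,d_H(X,Y)=1}f(Y).
$$
For $I\subseteq\{1,\ldots,n\}$, let $\cE_I$ be the span of the products $f_1(x_1)\cdots f_n(x_n)$ in which $f_i$ has sum zero for $i\in I$ and is constant for $i\notin I$. The space of all functions is the orthogonal sum of the spaces $\cE_I$, and $A$ acts on $\cE_I$ as the scalar $n(q-1)-q|I|$. Hence, the eigenspaces of $A$ are
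$$
\cE_d\deff\bigoplus_{|I|=d}\cE_I,\qquad \dim\cE_d=\binom nd(q-1)^d,\qquad 0\leq d\leq n.
$$
Let $\Lambda_q(n,d)$ be the set of integer-valued functions in $\cE_d$. It spans $\cE_d$. The first lemma is the usual argument for Lloyd's theorem~\cite{McSl}.

\begin{lemma}
\label{lem:lloyd}
If a perfect code exists in $Q^n$, then $d=(n(q-1)+1)/q$ is an integer, and $1_\cC-1_{\cC'}\in\Lambda_q(n,d)$ for any two perfect codes $\cC,\cC'\subseteq Q^n$.
\end{lemma}
\begin{proof}
A code $\cC$ is perfect if and only if $A1_\cC+1_\cC=1$. Therefore, both $1_\cC-1_{\cC'}$ and the nonzero function $1_\cC-|\cC|/q^n$ satisfy $Af=-f$. Thus, $-1=n(q-1)-qd$ for an integer $d$, and these functions belong to $\cE_d$.
\end{proof}

A \emph{lattice} $\Lambda$ of \emph{rank} $r$ is the set of integer combinations of $r$ linearly independent vectors in a Euclidean space. Its \emph{volume} $V(\Lambda)$ is the square root of the determinant of their Gram matrix, and $V(\{0\})\deff1$. A sublattice of finite index $j$ has volume $jV(\Lambda)$. For $r\geq1$ let
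$$
\delta(\Lambda)\deff V(\Lambda)^{2/r},\qquad
\tau(\Lambda)\deff\frac{100\pi(\log r+2)^2}{\delta(\Lambda)}.
$$
The lattice $\Lambda$ is \emph{semistable} if $\delta(L)\geq\delta(\Lambda)$ for every nonzero sublattice $L$, of any rank. The next lemma is known (see~\cite{Bos,Gra}), and we include its short proof.

\begin{lemma}
\label{lem:irreducible}
Let $G$ be a group of linear isometries which preserve a nonzero lattice $\Lambda$. If the real span of $\Lambda$ has no nonzero proper $G$-invariant subspace, then $\Lambda$ is semistable.
\end{lemma}
\begin{proof}
The volume of a sublattice of rank $j$ is the length of a nonzero vector in the lattice $\bigwedge^j\Lambda$. Hence, $\delta$ attains a minimum on the nonzero sublattices, and after scaling we can assume that this minimum is 1. Let $L$ be a sublattice of the largest rank for which $V(L)=1$. By minimality, $L$ contains all the points of $\Lambda$ in its span. Let $g\in G$ and $L'=gL$.

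The ratio $V(L')/V(L\cap L')$ is the volume of the projection of $L'$ on $(L\cap L')^\perp$. The ratio $V(L+L')/V(L)$ is the volume of the projection of $L'$ on $L^\perp$. These two lattices have the same rank, and the second is an orthogonal projection of the first. It follows that
$$
V(L+L')\,V(L\cap L')\leq V(L)\,V(L')=1.
$$
Both factors on the left are at least 1, so $V(L+L')=1$. By the choice of $L$, the lattices $L$ and $L'$ have the same span. This span is therefore $G$-invariant. Thus, $L=\Lambda$ and $\delta(\Lambda)=1$.
\end{proof}

The following result is the reverse Minkowski theorem, which was conjectured by Dadush.

\begin{theorem}[Regev and Stephens-Davidowitz {\cite[Theorem 1.2]{ReSt}}]
\label{thm:RM}
Let $\Lambda$ be a lattice of rank $r$ such that $V(L)\geq1$ for every sublattice $L$. If $t\geq10(\log r+2)$, then
$$
\sum_{f\in\Lambda}e^{-\pi t^2\|f\|^2}\leq\frac32 .
$$
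\end{theorem}

\begin{cor}
\label{cor:count}
Let $\Lambda$ be a semistable lattice of integer-valued functions on a finite set $\Omega$, and let $\tau=\tau(\Lambda)$.
\begin{itemize}
\item[(a)] For each $R\geq0$, there are at most $\frac32e^{\tau R}$ functions $f\in\Lambda$ with $\|f\|^2\leq R$.
\item[(b)] There is a set $\cS\subseteq\Omega$, with $|\cS|\leq2\tau|\Omega|$, which meets the support of every nonzero $f\in\Lambda$ whose values are in $\{-1,0,1\}$.
\end{itemize}
\end{cor}
\begin{proof}
Theorem~\ref{thm:RM}, applied to $\delta(\Lambda)^{-1/2}\Lambda$, gives $\sum_{f\in\Lambda}e^{-\tau\|f\|^2}\leq\frac32$. This implies (a).

To prove (b), put each point of $\Omega$ in $\cS$ independently with probability $1-e^{-\tau}<\tau$. If the values of $f$ are in $\{-1,0,1\}$, then $\cS$ misses its support with probability $e^{-\tau\|f\|^2}$. The sum of these probabilities over the nonzero $f$ is at most $\frac12$. By Markov's inequality, the probability that $|\cS|>2\tau|\Omega|$ is less than $\frac12$. Hence, some choice of $\cS$ has both properties.
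\end{proof}

\section{The Lattice of Integer Eigenfunctions}
\label{sec:lattice}

In order to apply Corollary~\ref{cor:count} to $\Lambda_q(n,d)$ we have to show that this lattice is semistable and that its volume is large. In subsection~\ref{sec:congruences} we prove that it is semistable and describe it by congruences. In subsection~\ref{sec:volume} we solve these congruences and find the volume.

\subsection{Semistability and congruences}
\label{sec:congruences}

\begin{lemma}
\label{lem:semistable}
The lattice $\Lambda_q(n,d)$ is semistable.
\end{lemma}
\begin{proof}
The lattice is preserved by the permutations of the coordinates and by the permutations of the symbols in each coordinate. Let $F\subseteq\cE_d$ be a nonzero invariant subspace. It is invariant under the operator $P_i$ which averages over the $i$-th coordinate, and hence under $\prod_{i\in I}(1-P_i)\prod_{i\notin I}P_i$, which is the projection on $\cE_I$. Therefore, $F\cap\cE_I\neq\{0\}$ for some $I$ of size $d$.

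The functions on $Q$ with sum zero form an absolutely irreducible representation of the symmetric group $S_q$. Their tensor product $\cE_I$ is thus irreducible under $(S_q)^n$, and $\cE_I\subseteq F$. By permuting the coordinates we obtain $F=\cE_d$. The claim follows from Lemma~\ref{lem:irreducible}.
\end{proof}

For $a\in Q$, let $e_a$ be the characteristic function of $\{a\}$. We define two bases for the functions on $Q$:
$$
\begin{array}{lll}
b_0\deff1, & b_1\deff e_1, & b_a\deff e_a-e_1\quad(2\leq a\leq q-1),\\[2pt]
g_0\deff1, & g_1\deff e_1-\frac1q, & g_a\deff e_a-e_1\quad(2\leq a\leq q-1).
\end{array}
$$
For $W=(w_1,\ldots,w_n)\in Q^n$, let $B_W(X)\deff\prod_i b_{w_i}(x_i)$ and $G_W(X)\deff\prod_i g_{w_i}(x_i)$. The functions $B_W$ form a basis over $\Z$ for the integer-valued functions on $Q^n$. The functions $G_W$ with $\wt(W)=d$ form a basis for $\cE_d$. Let $\Gamma$ be the lattice which they generate.

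\begin{lemma}
\label{lem:Gamma}
$\log_q\delta(\Gamma)=n-d-\frac{d}{q-1}$.
\end{lemma}
\begin{proof}
The functions $g_1,\ldots,g_{q-1}$ generate the same lattice as the functions $e_a-\frac1q$, $1\leq a\leq q-1$. The Gram matrix of the latter is the identity matrix minus $\frac1q$ times the all-one matrix. Hence, the Gram matrix $M$ of $g_1,\ldots,g_{q-1}$ has determinant $1/q$. Each $g_a$, $a\neq0$, is orthogonal to $g_0$, and $\|g_0\|^2=q$. The Gram matrix of $\Gamma$ is therefore block-diagonal, with a block $q^{n-d}M^{\otimes d}$ for each possible support of $W$. Such a block has order $(q-1)^d$ and determinant $q^{(n-d)(q-1)^d-d(q-1)^{d-1}}$.
\end{proof}

We write $U\preceq W$ if $U$ is obtained from $W$ by replacing some of its ones (possibly none) by zeroes.

\begin{lemma}
\label{lem:congruences}
A function $f=\sum_{\wt(W)=d}a_WG_W$, with real coefficients, belongs to $\Lambda_q(n,d)$ if and only if
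\begin{equation}
\label{eq:cong}
\sum_{W\succeq U}a_W\in q^{\,d-\wt(U)}\Z\qquad\text{for each $U\in Q^n$ with $\wt(U)\leq d$.}
\end{equation}
In particular, $\Lambda_q(n,d)\subseteq\Gamma$.
\end{lemma}
\begin{proof}
Since $g_1=b_1-\frac1qb_0$, we have $G_W=\sum_{U\preceq W}(-1/q)^{\wt(W)-\wt(U)}B_U$. Thus, (\ref{eq:cong}) says that the coefficient of $B_U$ in $f$ is an integer. For $\wt(U)=d$ it says that $a_U\in\Z$.
\end{proof}

\subsection{The volume}
\label{sec:volume}

We partition the words of weight $d$ into \emph{classes}. Two words are in the same class if they agree in every position where one of them has a symbol larger than 1. A class has \emph{type} $(m,k)$ if its words have $k$ ones and $m-k$ zeroes. Note that $m-k=n-d$, and that for $q=2$ there is only one class. The words of a class correspond to the $k$-subsets of $\{1,\ldots,m\}$, and each condition in~(\ref{eq:cong}) involves a single class.

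Let $Z(m,k)$ be the group of integer vectors $a=(a_S)$ indexed by these $k$-subsets. Let $\sigma_T(a)\deff\sum_{S\supseteq T}a_S$ and
$$
K(m,k)\deff\{a\in Z(m,k)~:~\sigma_T(a)\equiv0 \pmod{q^{\,k-|T|}}\ \text{ whenever } |T|\leq k\}.
$$
By Lemma~\ref{lem:congruences}, the index of $\Lambda_q(n,d)$ in $\Gamma$ is the product, over the classes, of the indices of $K(m,k)$ in $Z(m,k)$.

A set $T=\{j_1<\cdots<j_t\}\subseteq\{1,\ldots,m\}$ is a \emph{ballot set} if $j_i\geq2i$ for each $i$. By the ballot theorem, for $0\leq t\leq m/2$ the number of ballot sets of size $t$ is
$$
\beta(m,t)\deff\binom mt-\binom m{t-1}.
$$
Throughout this subsection $s\deff\min\{k,m-k\}$, so that
\begin{equation}
\label{eq:ballot}
\sum_{t=0}^s\beta(m,t)=\binom mk .
\end{equation}
The unimodularity which is proved within the next lemma is known from the work on inclusion matrices~\cite{Bie,Fra,Wil}.

\begin{lemma}
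\label{lem:index}
The index of $K(m,k)$ in $Z(m,k)$ is $q^{\,\ell}$, where $\ell=\sum_{t=0}^s(k-t)\beta(m,t)$.
\end{lemma}
\begin{proof}
We identify $a$ with the polynomial $\sum_Sa_S\prod_{j\in S}y_j$. Then $\sigma_T(a)$ is obtained by differentiating once with respect to each $y_j$, $j\in T$, and substituting 1 for all the variables.

Let $T=\{j_1<\cdots<j_t\}$ be a ballot set with $t\leq s$, and let $j'_i$ be the $i$-th smallest element outside $T$. Since $j_i\geq2i$, we have $j'_i<j_i$. Since $m-2t\geq k-t$, there is a set $R$ of $k-t$ elements which is disjoint from the $t$ pairs $\{j_i,j'_i\}$. Define
$$
a^T\deff\prod_{i=1}^t(y_{j_i}-y_{j'_i})\prod_{j\in R}y_j\ \in Z(m,k).
$$
We have $\sigma_T(a^T)=1$, and $\sigma_{T'}(a^T)=0$ unless $T'$ meets each of the $t$ pairs. Hence, if $\sigma_{T'}(a^T)\neq0$ and $T'\neq T$, then either $|T'|>t$, or $|T'|=t$ and the sum of the elements of $T'$ is smaller than that of $T$.

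Order the ballot sets of size at most $s$ by increasing size, and those of the same size by decreasing sum. The matrix with the entries $\sigma_{T'}(a^T)$ is then triangular, with ones on its diagonal. It is the product of the matrix whose rows are the forms $\sigma_{T'}$ and the matrix whose columns are the vectors $a^T$. By~(\ref{eq:ballot}) both factors are square integer matrices, and therefore both have determinant $\pm1$.

It follows that the congruences for these ballot sets alone define a subgroup of index $\prod_Tq^{\,k-|T|}=q^{\,\ell}$, which contains $K(m,k)$. It also follows that the vectors $q^{\,k-|T|}a^T$ generate a subgroup of index $q^{\,\ell}$. This subgroup is contained in $K(m,k)$, since $\sigma_{T'}(a^T)=0$ for every set $T'$ with $|T'|<|T|$. Thus, the index of $K(m,k)$ is $q^{\,\ell}$.
\end{proof}

Let
$$
u(m,k)\deff\binom mk^{-1}\sum_{t=0}^s(m-2t)\beta(m,t).
$$

\begin{theorem}
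\label{thm:volume}
Let $\kappa$ be a binomial random variable with $d$ trials and success probability $\frac1{q-1}$. Then
$$
\log_q\delta(\Lambda_q(n,d))=\E\,u(n-d+\kappa,\kappa).
$$
\end{theorem}
\begin{proof}
The number of ones in a uniformly chosen word of weight $d$ is distributed as $\kappa$, and the number of such words is the rank of $\Gamma$. Lemma~\ref{lem:Gamma} therefore says that $\log_qV(\Gamma)^2$ is the sum, over these words, of the number of zeroes minus the number of ones. A class of type $(m,k)$ contributes $(m-2k)\binom mk$ to this sum. By Lemma~\ref{lem:index} and~(\ref{eq:ballot}), its contribution to $\log_qV(\Lambda_q(n,d))^2$ is
$$
(m-2k)\binom mk+2\sum_{t=0}^s(k-t)\beta(m,t)=\binom mk u(m,k).
$$
The class has $\binom mk$ words, and $m=n-d+k$. The theorem follows by summing over the classes and dividing by the rank.
\end{proof}

\begin{lemma}
\label{lem:u}
If $0\leq k\leq m$ and $h=\lfloor m/2\rfloor$, then
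$$
u(m,k)\geq u(m,h)=2^m\binom mh^{-1}-1\geq\sqrt{\pi m/2}-1.
$$
\end{lemma}
\begin{proof}
By~(\ref{eq:ballot}), $u(m,k)$ is the average of the decreasing sequence $m-2t$, $0\leq t\leq s$, with the weights $\beta(m,t)$. It is therefore smallest when $s=h$. Summation of~(\ref{eq:ballot}) over $0\leq k\leq m$ gives $\sum_{t=0}^h(m-2t+1)\beta(m,t)=2^m$, which implies the equality. The last inequality follows from $2\binom{2j-1}{j-1}=\binom{2j}j\leq4^j/\sqrt{\pi j}$, $j\geq1$.
\end{proof}

\begin{cor}
\label{cor:binary}
If $n$ is odd, $d=\frac{n+1}2$, and $D=\binom nd$, then $\Lambda_2(n,d)$ has rank $D$ and $V(\Lambda_2(n,d))^2=2^{2^n-D}$. Hence, by Stirling's formula, $\log\delta(\Lambda_2(n,d))=\sqrt{\pi n/2}+O(1)$.
\end{cor}

\begin{example}
The lattice $\Lambda_2(3,2)$ consists of the integer-valued functions with sum zero which are constant on each of the four pairs of complementary words. It is the root lattice $A_3$ scaled by $\sqrt2$. The square of its volume is $2^3\cdot4=2^{8-3}$.
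\end{example}

\begin{cor}
\label{cor:delta}
If $\mu=n-d+\frac d{q-1}$, then $\log_q\delta(\Lambda_q(n,d))\geq\sqrt{\pi\mu/2}-2$.
\end{cor}
\begin{proof}
Since $u\geq0$, we can assume that $\mu\geq1$. The random variable $m=n-d+\kappa$ has mean $\mu$ and variance at most $\mu$. For $x\geq0$ we have $2\sqrt x\geq3x-x^2$, because $y^4-3y^2+2y=y(y-1)^2(y+2)$. The substitution $x=m/\mu$ gives
$$
\E\sqrt m\geq\sqrt\mu\Big(1-\frac1{2\mu}\Big)\geq\sqrt\mu-\frac12 .
$$
The claim now follows from Theorem~\ref{thm:volume} and Lemma~\ref{lem:u}.
\end{proof}

\section{The Number of Perfect Codes and Tilings}
\label{sec:codes}

In this section we prove the main bounds. The constants which are implied by the $O$-notation depend only on $q$.

\subsection{Perfect codes}

\begin{theorem}
\label{thm:main}
For every $q\geq2$, the number of perfect codes in $Q^n$ satisfies
$$
N_q(n)\leq\exp\Big(O\big(n\,q^{\,n-\sqrt{\pi n/q}}\big)\Big).
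$$
Moreover, there is a set $\cS\subseteq Q^n$ of size $O(n^2q^{\,n-\sqrt{\pi n/q}})$ such that $\cC\cap\cS\neq\cC'\cap\cS$ for any two distinct perfect codes $\cC,\cC'\subseteq Q^n$.
\end{theorem}
\begin{proof}
We can assume that a perfect code $\cC_0$ exists. Let $d$ be as in Lemma~\ref{lem:lloyd} and let $\Lambda=\Lambda_q(n,d)$. Since $n-d=\frac{n-1}q$ and $\frac d{q-1}\geq\frac nq$, we have $\mu\geq\frac{2n-1}q$ in Corollary~\ref{cor:delta}. Hence, $\log_q\delta(\Lambda)\geq\sqrt{\pi n/q}-3$. The rank of $\Lambda$ is at most $q^n$, and therefore
$$
\tau(\Lambda)\leq100\pi\,(n\log q+2)^2\,q^{\,3-\sqrt{\pi n/q}}.
$$
By Lemma~\ref{lem:semistable}, Corollary~\ref{cor:count} applies to $\Lambda$. By Lemma~\ref{lem:lloyd}, the mapping $\cC\mapsto1_\cC-1_{\cC_0}$ is an injection from the set of perfect codes into $\Lambda$, and
$$
\|1_\cC-1_{\cC_0}\|^2\leq|\cC|+|\cC_0|\leq\frac{2q^n}{n}.
$$
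The first claim follows from Corollary~\ref{cor:count}(a). If $\cC\neq\cC'$, then $1_\cC-1_{\cC'}$ is a nonzero function in $\Lambda$ with values in $\{-1,0,1\}$. The second claim thus follows from Corollary~\ref{cor:count}(b).
\end{proof}

For $q=2$, Theorem~\ref{thm:main} is the bound~(\ref{eq:new}).

A partition of $Q^n$ into two nonempty sets $\cC$ and $Q^n\setminus\cC$ is \emph{equitable} if $A1_\cC$ is constant on each of them. Perfect codes and multifold perfect codes yield such partitions.

\begin{theorem}
The number of equitable partitions of $Q^n$ into two sets is at most
$$
\exp\Big(O\big(n^2q^{\,n-\sqrt{\pi n/(2q-2)}}\big)\Big).
$$
\end{theorem}
\begin{proof}
For an equitable partition, $A1_\cC$ is a linear combination of $1_\cC$ and a constant function. Since $A$ preserves the functions with sum zero, $1_\cC-|\cC|/q^n\in\cE_d$ for some $1\leq d\leq n$. There are at most $nq^n$ choices for the pair $(d,|\cC|)$. If $\cC$ and $\cC'$ have the same pair, then $1_\cC-1_{\cC'}\in\Lambda_q(n,d)$ and $\|1_\cC-1_{\cC'}\|^2\leq q^n$. For every $d$ we have $\mu\geq\frac n{q-1}$ in Corollary~\ref{cor:delta}. The theorem follows from Lemma~\ref{lem:semistable} and Corollary~\ref{cor:count}(a).
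\end{proof}

\begin{remark}
A subset of $Q^n$ which meets every axis-parallel line exactly once is the graph of an $(n-1)$-ary quasigroup of order $q$. The difference of two such sets is in $\Lambda_q(n,n)$. Since $u(k,k)=k$, Theorem~\ref{thm:volume} gives $\delta(\Lambda_q(n,n))=q^{n/(q-1)}$. The logarithm of the number of these quasigroups is therefore $O(n^2q^{\,n(q-2)/(q-1)})$. For $q\geq8$ this is exponentially smaller than the bound $O((q-2)^n)$ of Potapov and Krotov~\cite{PoKr}.
\end{remark}

\subsection{Tilings with a $(0.5,n)$-cross}

As in~\cite{BuEt}, let $\Upsilon_n$ be the set of points of $\Z^n$ whose Manhattan distance from $\{-1,0\}^n$ is at most one. A set $\T\subseteq\Z^n$ is a \emph{tiling} with $\Upsilon_n$ if the sets $X+\Upsilon_n$, $X\in\T$, partition $\Z^n$. After scaling by $\frac12$ these are exactly the $\frac12\Z$-tilings with a $(0.5,n)$-cross. Let $T(n)$ be their number. For odd $n$ we use two results of Buzaglo and Etzion: every tiling with $\Upsilon_n$ is invariant under $4\Z^n$ \cite[Corollary 3.7]{BuEt}, and the tilings which are contained in $2\Z^n$ are in bijection with the binary perfect codes \cite[Theorem 4.1]{BuEt}. The mapping $\xi_{\bf 0}$ in the next proof also appears in~\cite{BuEt}.

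\begin{lemma}
\label{lem:tilings}
If $n=2^t-1$, then $N_2(n)\leq T(n)\leq N_2(n)^{n+1}$.
\end{lemma}
\begin{proof}
Only the second inequality needs a proof. A tiling $\T$ is determined by $\T_0=\T\cap\{0,1,2,3\}^n$. For $P\in\{0,1\}^n$ and $X\in\T_0$, let $\xi_P(X)$ be the binary word whose $i$-th entry is 0 if $x_i-p_i\equiv0$ or $1\pmod4$, and is 1 otherwise.

A point $Z$ belongs to $X'+\Upsilon_n$ if and only if all the differences $x'_i-z_i$ are in $\{-1,0,1,2\}$ and at most one of them is in $\{-1,2\}$. Hence, for $Y\in\{0,1\}^n$, the point $P+2Y$ belongs to $X+4\Z^n+\Upsilon_n$ if and only if $d_H(\xi_P(X),Y)\leq1$. For each $Y$ this holds for exactly one $X\in\T_0$. Thus, $\xi_P$ maps $\T_0$ bijectively onto a perfect code $\cC_P$.

Let $P_i$ be the $i$-th unit vector. We claim that the $n+1$ codes $\cC_{\bf 0},\cC_{P_1},\ldots,\cC_{P_n}$ determine $\T_0$. Let $Y=\xi_{\bf 0}(X)\in\cC_{\bf 0}$. The word $\xi_{P_i}(X)$ agrees with $Y$ outside the $i$-th position, so it is the unique word of $\cC_{P_i}$ within distance one from $Y$. The $i$-th entries of $Y$ and of this word form the pair $(0,1)$, $(0,0)$, $(1,0)$, or $(1,1)$, when $x_i=0,1,2$, or $3$, respectively. Hence, $X$ is recovered from $Y$, which proves the claim.
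\end{proof}

From Theorem~\ref{thm:main} and Lemma~\ref{lem:tilings} we obtain

\begin{cor}
If $n=2^t-1$, then the number of $\frac12\Z$-tilings with a $(0.5,n)$-cross satisfies
$$
\log\log T(n)\leq n-\sqrt{\pi n/2}+2\log n+O(1).
$$
\end{cor}

\subsection{The limit of the method}

The counting argument in Theorem~\ref{thm:main} uses only the lattice and the length of the vectors. We now show that this information cannot give a saving of order larger than $\sqrt n$.

\begin{theorem}
If $n$ is odd and large, then the number of functions $f\in\Lambda_2(n,\frac{n+1}2)$ with $\|f\|^2\leq\frac{2^n}{n+1}$ is at least $2^{2^{\,n-2\sqrt{\pi n/2}-O(\log n)}}$.
\end{theorem}
\begin{proof}
Let $j=\lceil\sqrt{\pi n/2}+2\log n\rceil$, $m=n-2j$, and $L=\Lambda_2(m,\frac{m+1}2)$. The rank $D$ of $L$ satisfies $2^m/(m+1)\leq D\leq2^m$. A cube of side $2\sqrt{\delta(L)}$ in the span of $L$ has volume $2^DV(L)$. By averaging, one of its translations contains at least $2^D$ points of $L$. Subtracting one of these points from all of them, we obtain $2^D$ functions $g\in L$ with $\|g\|^2\leq4D\delta(L)$. For each of them let
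$$
f(X)=g(x_1,\ldots,x_m)\prod_{i=1}^j(x_{m+2i}-x_{m+2i-1}).
$$
Each factor of the product belongs to $\Lambda_2(2,1)$ and has squared norm 2. Hence, $f\in\Lambda_2(n,\frac{n+1}2)$, and by Corollary~\ref{cor:binary},
$$
\|f\|^2=2^j\|g\|^2\leq4\cdot2^{\,n-j}\delta(L)=O(2^n/n^2).
$$
Since $\log D\geq n-2j-\log(n+1)$, the theorem follows.
\end{proof}

\section{The Number of Bent Functions}
\label{sec:bent}

In this section Corollary~\ref{cor:count} is applied to a second lattice. The \emph{Walsh transform} of $f:\Z_2^n\to\R$ is
$$
\widehat f(U)\deff\sum_{X\in\Z_2^n}(-1)^{U\cdot X}f(X).
$$
A Boolean function $\varphi:\Z_2^n\to\Z_2$ is \emph{plateaued} if the Walsh transform of $(-1)^\varphi$ takes its values in $\{0,\pm\lambda\}$ for some $\lambda>0$. It is \emph{bent} if all these values are $\pm2^{n/2}$. Let $h=\lfloor n/2\rfloor$ and
$$
\Pi_n\deff\{f:\Z_2^n\to\Z~:~\widehat f(U)\equiv0\pmod{2^h}\text{ for all }U\in\Z_2^n\}.
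$$
This is a lattice of rank $2^n$.

\begin{lemma}
\label{lem:Pi}
The lattice $\Pi_n$ is semistable, and $\log\delta(\Pi_n)=\sqrt{n/(2\pi)}+O(1)$.
\end{lemma}
\begin{proof}
A translation of the argument of $f$ changes only the signs of the values of $\widehat f$. Multiplication of $f$ by a character $(-1)^{U\cdot X}$ permutes these values. Thus, both operations are isometries which preserve $\Pi_n$. The characters span all the functions, so an invariant subspace is closed under multiplication by every function. If it is nonzero, then it contains the characteristic function of a point, and by translation of every point. Hence, $\Pi_n$ is semistable by Lemma~\ref{lem:irreducible}.

The matrix of the Walsh transform is the $n$-th Kronecker power of
$$
\begin{bmatrix}1&1\\1&-1\end{bmatrix}=
\begin{bmatrix}1&0\\1&1\end{bmatrix}
\begin{bmatrix}1&0\\0&-2\end{bmatrix}
\begin{bmatrix}1&1\\0&1\end{bmatrix}.
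$$
Up to unimodular factors on both sides, it is therefore a diagonal matrix in which $(-2)^t$ appears $\binom nt$ times. The volume of $\Pi_n$ is its index in the lattice of all integer-valued functions, and hence $\log V(\Pi_n)=\sum_{t=0}^h(h-t)\binom nt$. The identity $(n-2t)\binom nt=(n-t)\binom nt-(n-t+1)\binom n{t-1}$ and Stirling's formula now give
\begin{align*}
\log\delta(\Pi_n)&=2^{-n}\sum_{t=0}^h(n-2t)\binom nt+O(1)\\
&=2^{-n}(n-h)\binom nh+O(1)=\sqrt{\frac n{2\pi}}+O(1).\qedhere
\end{align*}
\end{proof}

\begin{theorem}
\label{thm:bent}
The number of plateaued functions in $n$ variables, and in particular the number of bent functions, is at most
$$
\exp\Big(O\big(n^2\,2^{\,n-\sqrt{n/(2\pi)}}\big)\Big).
$$
\end{theorem}
\begin{proof}
Let $\varphi$ be plateaued and let $f=(-1)^\varphi$. If $\widehat f$ is nonzero at exactly $j$ points, then $j\lambda^2=4^n$ by Parseval's identity. Since $\lambda$ is an integer and $j\leq2^n$, it follows that $\lambda$ is a power of two and $\lambda\geq2^{n/2}$. Thus, $f\in\Pi_n$ and $\|f\|^2=2^n$. By Lemma~\ref{lem:Pi} we have $\tau(\Pi_n)=O(n^22^{-\sqrt{n/(2\pi)}})$, and Corollary~\ref{cor:count}(a) completes the proof.
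\end{proof}

\begin{cor}
There is a constant $c>0$ such that, as the even integer $n$ tends to infinity, almost no Boolean function of degree at most $n/2$ is a sum of at most $c\,n^{-2}2^{\sqrt{n/(2\pi)}}$ bent functions. In particular, the conjecture of~\cite{Tok} fails for all sufficiently large even $n$.
\end{cor}
\begin{proof}
There are more than $2^{2^{n-1}}$ Boolean functions of degree at most $n/2$. The number of sums of at most $j$ bent functions is at most $(B(n)+1)^j$. By Theorem~\ref{thm:bent}, this is at most $2^{2^{n-2}}$ if $j\leq c\,n^{-2}2^{\sqrt{n/(2\pi)}}$ and $c$ is small enough.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Avg} S.~V. Avgustinovich, \emph{On a property of perfect binary codes}, Diskretn. Anal. Issled. Oper., 2 (1995), no.~1, 4--6 (in Russian).

\bibitem{Bie} T. Bier, \emph{Remarks on recent formulas of Wilson and Frankl}, European J. Combin., 14 (1993), 1--8.

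\bibitem{Bos} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, S\'eminaire Bourbaki, Exp. 795, Ast\'erisque, 237 (1996), 115--161.

\bibitem{BuEt} S. Buzaglo and T. Etzion, \emph{Tilings by $(0.5,n)$-crosses and perfect codes}, SIAM J. Discrete Math., 27 (2013), 1067--1081; arXiv:1107.5706.

\bibitem{EtVa94} T. Etzion and A. Vardy, \emph{Perfect binary codes: constructions, properties, and enumeration}, IEEE Trans. Inform. Theory, 40 (1994), 754--763.

\bibitem{EtVa98} T. Etzion and A. Vardy, \emph{On perfect codes and tilings: problems and solutions}, SIAM J. Discrete Math., 11 (1998), 205--223.

\bibitem{Fra} P. Frankl, \emph{Intersection theorems and mod $p$ rank of inclusion matrices}, J. Combin. Theory Ser. A, 54 (1990), 85--94.

\bibitem{GoWe} S.~W. Golomb and L.~R. Welch, \emph{Perfect codes in the Lee metric and the packing of polyominoes}, SIAM J. Appl. Math., 18 (1970), 302--317.

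\bibitem{Gra} D.~R. Grayson, \emph{Reduction theory using semistability}, Comment. Math. Helv., 59 (1984), 600--634.

\bibitem{KrAv} D.~S. Krotov and S.~V. Avgustinovich, \emph{On the number of 1-perfect binary codes: a lower bound}, IEEE Trans. Inform. Theory, 54 (2008), 1760--1765.

\bibitem{McSl} F.~J. MacWilliams and N.~J.~A. Sloane, \emph{The Theory of Error-Correcting Codes}, North-Holland, Amsterdam, 1977.

\bibitem{Phe} K.~T. Phelps, \emph{A general product construction for error correcting codes}, SIAM J. Algebraic Discrete Methods, 5 (1984), 224--228.

\bibitem{Pot} V.~N. Potapov, \emph{Upper bounds on the numbers of binary plateaued and bent functions}, arXiv preprint, 2023.

\bibitem{PoKr} V.~N. Potapov and D.~S. Krotov, \emph{On the number of $n$-ary quasigroups of finite order}, Discrete Math. Appl., 21 (2011), 575--585.

\bibitem{ReSt} O. Regev and N. Stephens-Davidowitz, \emph{A reverse Minkowski theorem}, Ann. of Math. (2), 199 (2024), 1--49.

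\bibitem{Rot} O.~S. Rothaus, \emph{On ``bent'' functions}, J. Combin. Theory Ser. A, 20 (1976), 300--305.

\bibitem{StSz} S.~K. Stein and S. Szab\'o, \emph{Algebra and Tiling}, Mathematical Association of America, Washington, DC, 1994.

\bibitem{Tok} N. Tokareva, \emph{On the number of bent functions from iterative constructions: lower bounds and hypotheses}, Adv. Math. Commun., 5 (2011), 609--621.

\bibitem{Vas} Yu.~L. Vasil'ev, \emph{On nongroup close-packed codes}, Problemy Kibernet., 8 (1962), 337--339 (in Russian).

\bibitem{Wil} R.~M. Wilson, \emph{A diagonal form for the incidence matrices of $t$-subsets vs.\ $k$-subsets}, European J. Combin., 11 (1990), 609--615.

\end{thebibliography}

\end{document}
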